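\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{condition}{Condition}
\newtheorem{definition}{Definition}
\newtheorem{algorithm}{Algorithm}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\CI}{\mathrm{CI}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator*{\argmin}{argmin}

\title{Post-selection inference for arbitrary selection rules\\ via distribution-free thinning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Data thinning lets an analyst explore one dataset freely and then run standard inference on another, but it requires a known parametric family. We remove this requirement. From independent responses with unknown distributions we construct two datasets, $U$ and $V$. A model may be chosen from $U$ by any rule, and the ordinary sandwich interval computed from $V$ has asymptotic coverage for the selected parameter \emph{conditional on all of $U$}. The selected model may be misspecified, and the number of features may exceed the sample size $n$. The two datasets are dependent; what we arrange is that $V$ is nearly unbiased given $U$.

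We also determine the cost of not knowing the distribution. Suppose that a pilot estimate gives the means to within $a$ and the error laws to within $\delta$, and that the candidate contrasts have Rademacher width $R$. Then the minimax interval length, in units of one standard error, is of order
\[
1+R\,\min\{\delta,\ a(a+\delta)\}.
\]
For binary responses, and for i.i.d.\ errors with an unknown law and finitely many moments, standard intervals are valid whenever $Ra^2\to0$. A pilot error of $o(n^{-1/4})$ therefore suffices for every family of contrasts. In sparse linear regression the method is valid up to sparsity $n^{2/3}$, ignoring logarithms, and no unbiased randomization of bounded variance can go further.
\end{abstract}

\section{Introduction}

A confidence interval is calibrated for a parameter that is named before the data are seen. When the data also choose the parameter, the calibration is lost \citep{berk,fithian}. The most convenient repair is to turn the response $Y$ into two datasets, one to explore and one for inference. The analyst then need not describe how the choice was made, and can use standard software. For a fixed design, this repair has so far required either a known distribution or a restricted selection rule.

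Section~\ref{sec:related} reviews what is known. Section~\ref{sec:contrib} explains how we dispense with both requirements.

\subsection{Existing approaches for splitting data}\label{sec:related}

Sample splitting \citep{cox} needs no model when the rows are i.i.d. With a fixed design and a misspecified mean, however, the held-out rows estimate a different parameter from the full design. Conditional methods \citep{lee,tian} keep the target but must be worked out for each selection rule. Simultaneous intervals \citep{berk} allow any rule, at a length that grows with the number of candidate targets.

If $Y_i$ is Gaussian with known variance, adding and subtracting Gaussian noise gives two independent responses with the same mean \citep{tian,rasines}. Data thinning extends this to many parametric families \citep{neufeld,dharamshi}, although provably not to the Bernoulli. Data fission \citep{leiner} allows dependent pieces and works with a conditional likelihood. For binary data outside a correct model, this leads to a modified target \citep{discussion,ancell}. \citet{orth} test selected hypotheses for general distributions by subtracting a conditional mean that is estimated under the null.

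A further line of work applies Gaussian noise to non-Gaussian data and restricts the selection instead. \citet{rasines} require a convex selection event in $r$ linear statistics, with probability much larger than $r^{3/2}n^{-1/2}$. \citet{lei} treats rules that see the noisy response only through its inner products with the features. Our starting point is the score thinning of \citet{perry}, which covers penalized M-estimators with non-identically distributed data. Their theorem assumes a fixed number of features, local alternatives, and a selection region that is asymptotically a finite union of convex sets. They leave open growing dimension, penalties such as the group lasso, and the broader question of thinning without distributional assumptions.

\subsection{Contributions of this paper}\label{sec:contrib}

We answer the broader question for independent responses, with matching upper and lower bounds. The resulting methods allow growing dimension and any penalty, as well as cross-validation, trees, or inspection of plots. They rest on three insights.

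\begin{description}[leftmargin=0cm]
\item[Insight 1:] Independence of $U$ and $V$ is more than is needed. Sandwich intervals tolerate unequal variances and non-Gaussian errors, so it is enough that $V$ has independent coordinates and nearly the right mean \emph{given $U$}.
\item[Insight 2:] This can be arranged for general distributions in two ways. Weighting a residual by the inverse density of the added noise leaves a bias that is a \emph{product} of two estimation errors. Adding and subtracting a \emph{copy of the error} leaves a bias that depends only on how well the error law is known.
\item[Insight 3:] The remaining biases are independent and centered. A selection rule can therefore amplify them only by the Rademacher width of its candidate contrasts. Some rule achieves this amplification, whatever method is used for inference.
\end{description}

Some ingredients are borrowed. The weighted response has the algebraic form of the doubly robust pseudo-outcomes of \citet{rrz} and \citet{kennedy}, and we cross-fit as in \citet{dml}. The symmetry of an error and its copy underlies the Noisier2Noise denoising method \citep{moran}; see also \citet{monroy}. Our minimax formulation, in which pilots are known only through their errors, follows \citet{bkw}. To our knowledge, the weighted thinning, the coverage guarantees and the minimax length are new.

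Section~\ref{sec:setup} formalizes Insights 1 and 2. Section~\ref{sec:thin} bounds the bias when the distribution is estimated. Section~\ref{sec:glm} deduces coverage in generalized linear models, and Section~\ref{sec:opt} proves optimality. Section~\ref{sec:disc} discusses limitations. All proofs are in the appendices.

\section{Valid post-selection inference via conditional unbiasedness}\label{sec:setup}

\subsection{Setting}

Let $Y_1,\dots,Y_n$ be independent real responses with means $\mu_i$, and let $F_i$ be the law of $\varepsilon_i=Y_i-\mu_i$. These may change with $n$. Finite-sample statements are conditional on the design, on any external data, and on the analyst's random seed. These are also included whenever we condition on $U$.

The analyst sees a randomized response $U$ and chooses a target. The simplest targets are contrasts $t^\top\mu$. Let $T\subset\RR^n$ be a nonempty compact set of unit vectors containing the contrasts that might be chosen, and define
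\[
\|x\|_T=\max_{t\in T}|t^\top x|,\qquad R=R(T)=\EE\|S\|_T,
\]
where $S$ has independent uniform $\pm1$ coordinates. Always $3^{-1/2}\le R\le\sqrt n$, and the upper value corresponds to the whole sphere. For an $n\times p$ design $X$, let $T_s$ consist of the unit vectors in the column spaces $\col(X_E)$ with $|E|\le s$. Lemma~\ref{lem:width} shows that, for every design,
\begin{equation}\label{eq:Ts}
R(T_s)^2\le 6s\log(ep/s).
\end{equation}

\begin{definition}\label{def:thin}
Write $\nu=\EE[V\mid U]$. The pair $(U,V)$ is a \emph{thinning for $T$} if
\begin{enumerate}[(i)]
\item $V_1,\dots,V_n$ are independent given $U$;
\item $\max_i\EE[(V_i-\nu_i)^4\mid U]=O_p(1)$ and $\max_i 1/\Var(V_i\mid U)=O_p(1)$;
\item $\|\nu-\mu\|_\infty+\|\nu-\mu\|_T=o_p(1)$.
\end{enumerate}
\end{definition}

Given $U$, such a $V$ is an ordinary heteroskedastic dataset, and whatever was selected is fixed.

\subsection{Gaussian noise is not enough}

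Gaussian noise makes the two datasets uncorrelated. Against arbitrary rules, this fails for every non-Gaussian error law, even when there is only one candidate target.

\begin{proposition}\label{prop:gauss}
Let $\mu=0$, and let the errors be i.i.d.\ from a fixed non-Gaussian law with variance $\sigma^2\in(0,\infty)$. Put $U=Y+\gamma W$ and $V=Y-W/\gamma$, where $\gamma>0$ and $W\sim N(0,\sigma^2I)$ is independent of $Y$. For every $\eta>0$ there are events $A_n$ determined by $U$ such that $\lim\Pr(A_n)>0$ and
\[
\lim_{n\to\infty}\Pr\Big(|\bar V|\le z_{1-\alpha/2}\,\sigma\sqrt{(1+\gamma^{-2})/n}\ \Big|\ A_n\Big)<\eta .
\]
\end{proposition}

These events are not functions of the noisy score, so there is no conflict with \citet{perry}.

\subsection{Two identities}

Both identities concern a single response $Y=\mu+\varepsilon$.

\begin{lemma}\label{lem:weight}
Let $K(u\mid y)>0$ be a transition density with respect to a $\sigma$-finite measure, and draw $U\sim K(\cdot\mid Y)$. Let $q(u)=\EE K(u\mid Y)$. For a number $\hat\mu$ and a probability density $\hat q$, put
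\begin{equation}\label{eq:V}
V=\hat\mu+(Y-\hat\mu)\,\frac{\hat q(U)}{K(U\mid Y)} .
\end{equation}
Then
\begin{equation}\label{eq:dr}
\EE[V\mid U]-\mu=(\mu-\hat\mu)\Big(\frac{\hat q(U)}{q(U)}-1\Big),
\end{equation}
and the second factor has mean zero.
\end{lemma}

Thus $V$ is always unbiased, and it is unbiased given $U$ if either $\hat\mu$ or $\hat q$ is correct.

\begin{lemma}\label{lem:copy}
Let $\varepsilon'$ be an independent copy of $\varepsilon$, and let $\zeta$ be independent of both. Put $U=Y+\varepsilon'+\zeta$ and $V=Y-\varepsilon'$. Given $U$, the law of $V$ is symmetric about $\mu$.
\end{lemma}

\section{Thinning when the distribution is unknown}\label{sec:thin}

We now replace the unknown quantities in Lemmas~\ref{lem:weight} and \ref{lem:copy} by estimates.

\subsection{Thinning by weighting the residuals}\label{sec:weighted}

Fix a partition $\{1,\dots,n\}=I_0\cup I_1\cup I_2$. The set $I_0$ is small, possibly empty, and has size $m$. Put $U_i=Y_i$ for $i\in I_0$. For the other rows draw $U_i\sim K(\cdot\mid Y_i)$ independently, and let $q_i$ be the density of $U_i$.

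The pilots are computed from $U$ itself. For $j=1,2$, use $(U_l)_{l\notin I_j}$ to form an estimate $\hat\mu^{(j)}$ of $\mu$, and probability densities $\hat q_i$ for $i\in I_j$. Any method may be used. The \emph{pilot error} is
\[
A=\max_{j=1,2}\ \max_{i\in I_0\cup I_j}|\hat\mu^{(j)}_i-\mu_i| .
\]
For $i\in I_j$, set $\hat\mu_i=\hat\mu_i^{(j)}$ and define $V_i$ by \eqref{eq:V}. For $i\in I_0$, set $V_i=\hat\mu^{(1)}_i+N_i$ with fresh standard normal $N_i$; this term only keeps the conditional variance positive. We call the construction \emph{weighted thinning}. Its bias bound needs nothing beyond independence and finite means.

\begin{theorem}[Weighted thinning]\label{thm:weighted}
The $V_i$ are independent given $U$. For $a,\rho\ge0$, let $\mathcal A$ be the event that $A\le a$ and $\sup_u|\hat q_i(u)/q_i(u)-1|\le\rho$ for all $i\notin I_0$. On $\mathcal A$ we have $\|\nu-\mu\|_\infty\le a\max(1,\rho)$. For every $x>0$,
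\[
\Pr\Big(\mathcal A\ \text{ and }\ \|\nu-\mu\|_T>a\sqrt m+2a\rho\,(R+\sqrt{8x})\Big)\le2e^{-x}.
\]
\end{theorem}

For real responses we use additive noise. Its tails must be heavy enough to keep the weights under control.

\begin{condition}\label{cond:k}
The noise density $k$ is fixed, symmetric, positive and twice continuously differentiable. It has finite variance, and $|k'|+|k''|\le Lk$ for a constant $L$.
\end{condition}

Define
\[
\Lambda(x)=\sup_{u\in\RR,\ |y|\le|x|}\frac{k(u-y)}{k(u)},\qquad \Psi(x)=(1+|x|)^4\Lambda(x)^3 .
\]

\begin{condition}\label{cond:F}
For a constant $M$ and all $i$, $\int\Psi\,dF_i\le M$ and $\Var(Y_i)\ge1/M$.
\end{condition}

For example, the Student density $k(u)\propto(1+u^2/h^2)^{-2}$ has variance $h^2$ and $\Lambda(x)\le(1+|x|/h)^4$. Sixteen bounded moments then suffice, for any $h>0$. The errors may be skewed or discrete. We compare error laws by
\[
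d(F,G)=\sup_{u\in\RR}\ \max_{j\in\{0,1\}}\Big|\int x^j\,\frac{k(u-x)}{k(u)}\,d(F-G)(x)\Big| .
\]
This distance is weak enough that empirical laws converge in it at the parametric rate (Lemma~\ref{lem:resid}).

\begin{corollary}\label{cor:weighted}
Suppose that $A=O_p(a)$. Weighted thinning is a thinning for $T$ in each of the following cases.
\begin{enumerate}[(a)]
\item \emph{General error laws.} Conditions~\ref{cond:k} and \ref{cond:F} hold, $K(u\mid y)=k(u-y)$, and $\hat q_i(u)=(k*G_i)(u-\hat\mu_i)$. The estimated laws $G_i$ satisfy $\max_i\int\Psi\,dG_i=O_p(1)$ and $\max_id(F_i,G_i)=O_p(\delta)$, and
\[
a\sqrt m+Ra(a+\delta)\to0 .
\]
In particular, with $m=0$ and each $G_i$ a point mass at zero, $Ra\to0$ suffices.
\item \emph{I.i.d.\ errors with unknown law.} Conditions~\ref{cond:k} and \ref{cond:F} hold, $K$ and $\hat q_i$ are as in (a), and all the $F_i$ are equal. For $i\in I_j$, $G_i$ is the centered empirical law of $(Y_l-\hat\mu_l^{(j)})_{l\in I_0}$. For some $\bar R\ge R$ we have $m=\lceil\bar R\rceil$ and $\bar Ra^2\to0$.
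\item \emph{Binary responses.} $Y_i\in\{0,1\}$, $\Var(Y_i)\ge1/M$ and $m=0$. The kernel $K$ flips $Y_i$ with a fixed probability $\omega\in(0,1/2)$. We take $\hat\mu_i\in[0,1]$ and $\hat q_i(u)=\hat\mu_iK(u\mid1)+(1-\hat\mu_i)K(u\mid0)$, and $Ra^2\to0$.
\end{enumerate}
\end{corollary}

The last statement of (a) allows arbitrary heteroskedasticity and uses no variance estimate. In (b) and (c), a pilot error $a=o(n^{-1/4})$ allows $T$ to be the whole sphere.

In (c) the selection data are binary, so software for penalized logistic regression applies unchanged. If $\mu_i=\hat\mu_i=1/2$, then $U_i$ carries a fraction $f=(1-2\omega)^2$ of the Fisher information and $\Var(V_i)=\Var(Y_i)/(1-f)$. This is the allocation that an exact thinning would give.

\subsection{Thinning by resampling the errors}\label{sec:copy}

Let $G_1,\dots,G_n$ be centered laws that are known or estimated from external data. Draw $\varepsilon_i'\sim G_i$ and $\zeta_i\sim k$, all independently, and put
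\[
U_i=Y_i+\varepsilon_i'+\zeta_i,\qquad V_i=Y_i-\varepsilon_i' .
\]
We call this \emph{copy thinning}. The jitter $\zeta_i$ hides fine differences between $F_i$ and $G_i$, and may have any fixed positive variance. If $G_i=F_i$, then apart from the jitter $U$ and $V$ have the same variances as under Gaussian thinning with $\gamma=1$.

\begin{theorem}[Copy thinning]\label{thm:copy}
Assume Conditions~\ref{cond:k} and \ref{cond:F}, and suppose that $\int\Psi\,dG_i\le M$ and $d(F_i,G_i)\le\delta$ for all $i$. The $V_i$ are independent given $U$. There is a constant $C=C(k,M)$ such that, for every $\mu\in\RR^n$ and every value of $U$,
\[
\EE[(V_i-\nu_i)^4\mid U]\le C,\qquad\Var(V_i\mid U)\ge1/C,\qquad\|\nu-\mu\|_\infty\le C\delta .
\]
Moreover $\EE\|\nu-\mu\|_T\le CR\delta$. Hence $(U,V)$ is a thinning for $T$ if $R\delta\to0$.
\end{theorem}

Nothing is assumed here about the means. For i.i.d.\ errors, the law can be learned from a calibration sample.

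\begin{corollary}\label{cor:copy}
Assume Conditions~\ref{cond:k} and \ref{cond:F}, with i.i.d.\ errors. Suppose that $m$ further independent observations have the same error law. Suppose that their means are estimated, from yet other independent data, with maximal error $O_p(a)$. Let every $G_i$ be the centered empirical law of the $m$ residuals. If $R(m^{-1/2}+a^2)\to0$, then copy thinning is a thinning for $T$.
\end{corollary}

\section{Application to generalized linear models}\label{sec:glm}

Let $b\in C^3(\RR)$ be a fixed function with $\ddot b>0$. Let $X_E$ have full column rank and rows $x_{i,E}^\top$. The target and its estimator are
\[
\theta^E=\argmin_\theta\sum_{i=1}^n\{b(x_{i,E}^\top\theta)-\mu_ix_{i,E}^\top\theta\},\qquad
\hat\theta^E=\argmin_\theta\sum_{i=1}^n\{b(x_{i,E}^\top\theta)-V_ix_{i,E}^\top\theta\}.
\]
The target is the projection parameter studied by \citet{perry}. It involves all $n$ rows and does not depend on the randomization once $E$ is given.

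For a nonzero contrast $\xi\in\RR^{|E|}$, put $D=\diag\{\ddot b(x_{i,E}^\top\theta^E)\}$ and $g=X_E(X_E^\top DX_E)^{-1}\xi$. Define $\hat D$ and $\hat g$ in the same way from $\hat\theta^E$. The usual sandwich interval is
\[
\CI=\big[\xi^\top\hat\theta^E\pm z_{1-\alpha/2}\,\hat\sigma\big],\qquad
\hat\sigma^2=\sum_{i=1}^n\hat g_i^2\{V_i-\dot b(x_{i,E}^\top\hat\theta^E)\}^2 .
\]
If $\hat\theta^E$ does not exist, we count this as a failure to cover.

Let $h_E$ be the largest diagonal entry of the projection onto $\col(X_E)$. We ask the selected model to satisfy conditions of the kind used for a fixed model.

\begin{condition}\label{cond:glm}
One of the following holds.
\begin{enumerate}[(i)]
\item $b(x)=x^2/2$ and $h_E=o_p(1)$.
\item $\theta^E$ exists, $\|\mu\|_\infty+\|X_E\theta^E\|_\infty=O_p(1)$, and $|E|\,(h_E+\|g\|_\infty/\|g\|_2)=o_p(1)$.
\end{enumerate}
\end{condition}

\begin{theorem}[Post-selection inference for arbitrary rules]\label{thm:glm}
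Let $(U,V)$ be a thinning for $T$. Let $(X_E,\xi)$ be any measurable function of $U$ such that the unit vectors of $\col(X_E)$ lie in $T$. Under Condition~\ref{cond:glm},
\begin{equation}\label{eq:cover}
\Pr\big(\xi^\top\theta^E\in\CI\mid U\big)\ge1-\alpha-o_p(1),
\end{equation}
and $\hat\sigma=O_p\big(\|g\|_2\{1+\|\mu-\dot b(X_E\theta^E)\|_\infty\}\big)$. If $\mu=\dot b(X_E\theta^E)$ with probability tending to one, then the conditional coverage converges in probability to $1-\alpha$.
\end{theorem}

The length has the same order as for a model fixed in advance. Averaging \eqref{eq:cover} gives the same bound conditional on the selected model alone, even when every model has vanishing selection probability. It also gives limiting coverage at least $1-\alpha$ given any selection event whose probability is bounded away from zero, which is the guarantee of \citet{perry}. When $T$ is the whole sphere, the columns of $X_E$ may themselves be built from $U$.

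The next corollary verifies all the hypotheses in a standard high-dimensional model. Algorithm~\ref{alg} is the procedure of Corollary~\ref{cor:weighted}(b).

\begin{algorithm}[Weighted thinning for i.i.d.\ errors]\label{alg}
\emph{Input:} data $(X,Y)$, a density $k$, and a bound $\bar R\ge R(T)$.
\begin{enumerate}
\item Take $m=\lceil\bar R\rceil$ rows as $I_0$ and halve the rest into $I_1$ and $I_2$. Add independent noise with density $k$ to the responses outside $I_0$, giving $U$.
\item For $j=1,2$, regress $U$ on $X$ in the rows $I_{3-j}$ to get $\hat\mu^{(j)}$. Let $r^{(j)}_l$, $l\in I_0$, be its centered residuals.
\item Put $V_i=\hat\mu_i^{(1)}+N_i$ for $i\in I_0$. For $i\in I_j$, $j=1,2$, put
\[
V_i=\hat\mu_i^{(j)}+\big(Y_i-\hat\mu_i^{(j)}\big)\,\frac{m^{-1}\sum_{l\in I_0}k\big(U_i-\hat\mu_i^{(j)}-r_l^{(j)}\big)}{k(U_i-Y_i)} .
\]
\item Choose $E$ and $\xi$ from $(X,U)$ in any way.
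\end{enumerate}
\emph{Output:} the sandwich interval from the regression of $V$ on $X_E$.
\end{algorithm}

\begin{corollary}\label{cor:sparse}
Let $p\ge n$, and let the rows of $X$ be i.i.d.\ $N(0,\Sigma)$, with the eigenvalues of $\Sigma$ in $[1/M,M]$. Let $Y=X\beta+\varepsilon$, where $\beta$ has at most $s\ge1$ nonzero entries and the errors are i.i.d.\ and independent of $X$. Assume Conditions~\ref{cond:k} and \ref{cond:F}, and
\[
(s\log p)^{3/2}\log n=o(n).
\]
Run Algorithm~\ref{alg} with $\bar R^2=6s\log(ep/s)$ and a lasso pilot. Then least squares intervals satisfy \eqref{eq:cover} for every rule that selects at most $s$ features and any contrast.

The same holds for copy thinning after $2m=o(n)$ rows are set aside for calibration, provided that $(s\log p)^{3/2}\log n=o(m)$. The target is then defined by the remaining rows.
\end{corollary}

Here a lasso on $n'$ rows uses the penalty level $C_0\sqrt{\log p/n'}$, for a large enough constant $C_0=C_0(k,M)$.

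\section{Optimality}\label{sec:opt}

Our two bias bounds are $Ra(a+\delta)$ and $R\delta$. We now show that the smaller of the two cannot be improved.

Suppose that the pilot reports zero means and standard normal errors, and is accurate to within $a$ and $\delta$. That is, let $\mathcal P(a,\delta)$ be the set of product laws satisfying Condition~\ref{cond:F} with $|\mu_i|\le a$ and $d(F_i,N(0,1))\le\delta$ for all $i$.

A \emph{procedure} has two parts. The first randomizes each response separately and independently, in any manner such that
\[
\EE[U_i\mid Y_i]=Y_i,\qquad\Var(U_i\mid Y_i)\le\Gamma .
\]
This constraint keeps $U$ useful for selection. The second part returns an interval $\CI$ computed from $Y$, $U$ and auxiliary randomness. It may use full knowledge of the selection rule $\hat t:\RR^n\to T$. The procedure is \emph{valid} if $\Pr(\hat t(U)^\top\mu\in\CI)\ge1-\alpha$ for every measurable rule and every law in $\mathcal P(a,\delta)$. Let $L^*$ be the infimum, over valid procedures, of the supremum of the expected length over rules and laws.

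\begin{theorem}[Minimax length]\label{thm:minimax}
Fix $\alpha\in(0,1/2)$, a density $k$ satisfying Condition~\ref{cond:k}, and $\Gamma\ge1+\int x^2k(x)\,dx$. Let $M$ be at least a constant $M_0(k)$. Let $0<a\le1$ and $0\le\delta\le1$, and suppose that some $t\in T$ has $\|t\|_\infty\le a$. Then
\[
L^*\ \asymp\ 1+R(T)\,\min\{\delta,\ a(a+\delta)\},
\]
with constants that depend only on $(\alpha,k,\Gamma,M)$. The upper bound is attained by copy thinning or by weighted thinning.
\end{theorem}

The theorem holds for every $n$. The assumption on $\|t\|_\infty$ excludes the case in which the pilot alone determines every target better than the data do. The lower bound uses only unconditional coverage, so it also applies to conditionally valid intervals.

Up to constants, the excess length has three regimes:
\[
R\delta\quad(\delta\le a^2),\qquad Ra^2\quad(a^2\le\delta\le a),\qquad Ra\delta\quad(\delta\ge a).
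\]
When $a=\delta=1$, the length is of order $R$, as for simultaneous inference with bounded errors. Some knowledge of the means or of the error laws is therefore necessary if thinning is to avoid that cost.

One might hope to do better by exploiting the structure of a particular model. For sparse regression the exponent $2/3$ in Corollary~\ref{cor:sparse} cannot be improved. This remains true for Gaussian errors, and for randomizations that act on all the responses jointly.

\begin{proposition}\label{prop:sparse}
Let $X$ have i.i.d.\ $N(0,1)$ entries, and let $Y\mid X\sim N(X\beta,\sigma^2I)$. Write $\Pr_0$ for the case $\beta=0$, $\sigma=1$. Suppose that $s\le n/2$, $s^2=o(p)$ and $s/n^{2/3}\to\infty$. Let $U$ be generated from $(X,Y)$ so that $\EE[U\mid X,Y]=Y$ and, under $\Pr_0$, $\|\Var(U\mid X,Y)\|_{\rm op}=O_p(1)$.

There is a rule $\hat t(X,U)\in T_s$ with the following property. Suppose that $\CI$ covers $\hat t^\top X\beta$ with probability at least $1-\alpha-o(1)$, uniformly over $s$-sparse $\beta$ and $\sigma^2\in[1/2,1]$. Then, for every $x>0$,
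\[
\liminf_{n\to\infty}\ {\Pr}_0(\text{length of }\CI>x)\ge1-2\alpha .
\]
\end{proposition}

By comparison, the intervals of Corollary~\ref{cor:sparse} for such contrasts have length $O_p(1)$ under $\Pr_0$.

\section{Discussion}\label{sec:disc}

Thinning does not need a parametric family. It needs an estimate of the means or of the error laws, and Theorem~\ref{thm:minimax} says how accurate that estimate must be. The selection rule enters only through the width of its candidate set.

Several limitations remain. Our optimality results concern rates. With additive noise, weighting inflates the variance by a constant factor that may be large, so copy thinning is preferable when it applies. Copy thinning, as presented, offers only an even split. The guarantee \eqref{eq:cover} allows an exceptional set of values of $U$ with vanishing probability. We have not studied finite-sample performance numerically. Our results also concern new randomizations, and do not settle how far the Gaussian algorithm of \citet{perry} extends for particular penalties.

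Finally, the proof of Lemma~\ref{lem:weight} applies unchanged to any integrable function of $Y$, including the score of a general loss. This suggests an extension beyond generalized linear models. Dependent responses would need a different argument.

\appendix

\section{Supporting theory}

We write $c$ and $C$ for positive constants that may change from line to line, and $\circ$ for the entrywise product.

\subsection{Amplification of independent biases}

\begin{lemma}\label{lem:width}
Let $Z_1,\dots,Z_n$ be independent and centered, with $|Z_i|\le r$. Then
\[
\EE\|Z\|_T\le rR,\qquad\Var\|Z\|_T\le4r^2,\qquad\Pr\big(\|Z\|_T>r(R+\sqrt{8x})\big)\le e^{-x}.
\]
Moreover, \eqref{eq:Ts} holds for $1\le s\le p$.
\end{lemma}

\begin{proof}
Assume $r>0$. Given $Z$, draw independent signs with $\EE[S_i\mid Z]=Z_i/r$. Marginally they are independent and uniform, so Jensen's inequality gives the first bound.

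Let $t$ attain $\|Z\|_T$. Resampling $Z_i$ lowers $\|Z\|_T$ by at most $2r|t_i|$, so the Efron--Stein inequality gives the second bound.

A convex 1-Lipschitz function of independent $[0,1]$-valued variables exceeds its mean by more than $y$ with probability at most $e^{-y^2/2}$ \citep[Theorem 6.10]{blm}. Rescaling gives the third bound.

Finally, let $P$ be a projection of rank at most $s$, and let $N\sim N(0,I)$ be independent of $S$. Then
\[
\EE e^{\|PS\|^2/4}=\EE e^{S^\top PN/\sqrt2}\le\EE e^{\|PN\|^2/4}\le2^{s/2}.
\]
Jensen's inequality gives $e^{R(T_s)^2/4}\le\binom ps2^{s/2}$, which implies \eqref{eq:Ts}.
\end{proof}

\subsection{Properties of the noise density}

The function $\Lambda$ is even and nondecreasing in $|x|$. It satisfies $1\le\Lambda(x)\le e^{L|x|}$ and $\Lambda(x+y)\le\Lambda(x)\Lambda(y)$. Hence $\Psi$ and $H(x)=(1+|x|)\Lambda(x)$ are also submultiplicative. By definition,
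\begin{equation}\label{eq:ratio}
1/\Lambda(x)\le k(u-x)/k(u)\le\Lambda(x).
\end{equation}
Integrating, and using Jensen's inequality for the lower bound, we obtain
\begin{equation}\label{eq:conv}
k/M\le k*G\le Mk\qquad\text{whenever }\textstyle\int\Lambda\,dG\le M .
\end{equation}
We also use the following case of the Cauchy--Schwarz inequality. For random variables $Z$ and $w>0$ and any number $z$,
\begin{equation}\label{eq:cs}
\EE[(Z-z)^2/w]\ge(\Var Z)^2\big/\,\EE[(Z-z)^2w].
\end{equation}

\subsection{The empirical law of residuals}

\begin{lemma}\label{lem:resid}
Assume Condition~\ref{cond:k}. Let $\varepsilon_1,\dots,\varepsilon_m$ be i.i.d.\ from a centered law $F$ with $\int\Psi\,dF\le M$. Let $\max_l|\Delta_l|=O_p(a)$ with $a\le1$, and let $G$ be the centered empirical law of the $\varepsilon_l+\Delta_l$. Then $\int\Psi\,dG=O_p(1)$ and $d(F,G)=O_p(m^{-1/2}+a)$. If $\Delta$ is independent of $\varepsilon$, then $d(F,G)=O_p(m^{-1/2}+a^2)$.
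\end{lemma}

\begin{proof}
Subtracting the average of the $\Delta_l$ does not change $G$, so assume $\sum_l\Delta_l=0$. Put $A=\max_l|\Delta_l|$. The atoms of $G$ are $\varepsilon_l+\Delta_l-\bar\varepsilon$, where $\bar\varepsilon=O_p(m^{-1/2})$. Submultiplicativity gives $\int\Psi\,dG=O_p(1)$.

Let $\varphi$ be a $C^1$ function with $|\varphi|,|\varphi'|\le CH$. For a fixed $w\in\RR^m$, Fubini's theorem gives
\[
\sum_lw_l\Big\{\varphi(\varepsilon_l)-\int\varphi\,dF\Big\}=-\int\varphi'(x)\sum_lw_l\{1(\varepsilon_l\le x)-F(x)\}\,dx .
\]
Markov's inequality gives $F(1-F)\le M/\Psi$. Since $\Lambda(x)\ge k(0)/k(x)$, we have $H(x)/\sqrt{\Psi(x)}\le C\sqrt{k(x)}/(1+|x|)$, which is integrable by Cauchy--Schwarz. Therefore
\begin{equation}\label{eq:emp}
\EE\sup_\varphi\Big|\sum_lw_l\Big\{\varphi(\varepsilon_l)-\int\varphi\,dF\Big\}\Big|\le C\|w\|_2\int H\sqrt{F(1-F)}\,dx\le C\|w\|_2 .
\end{equation}

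Each test function $f(x)=x^jk(u-x)/k(u)$ in the definition of $d$ satisfies $|f|,|f'|,|f''|\le CH$. By Taylor's theorem,
\[
\Big|\int f\,dG-\frac1m\sum_l\{f(\varepsilon_l)+\Delta_lf'(\varepsilon_l)\}\Big|
\le C(|\bar\varepsilon|+A^2)\,H(A+|\bar\varepsilon|)\,\frac1m\sum_lH(\varepsilon_l).
\]
The right side is $O_p(m^{-1/2}+a^2)$. By \eqref{eq:emp}, $m^{-1}\sum_lf(\varepsilon_l)-\int f\,dF=O_p(m^{-1/2})$ uniformly in $f$.

The remaining term $m^{-1}\sum_l\Delta_lf'(\varepsilon_l)$ is always $O_p(a)$, uniformly in $f$. If $\Delta$ is independent of $\varepsilon$, condition on $\Delta$ and apply \eqref{eq:emp} with $\varphi=f'$ and $w=\Delta/m$. Because $\sum_l\Delta_l=0$, the term is then $O_p(am^{-1/2})$.
\end{proof}

\section{Proofs of main text results}

\subsection{Proof of Proposition~\ref{prop:gauss}}

Let $f(U_1)=\EE[V_1\mid U_1]$, and let $\chi$ be the characteristic function of $\varepsilon_1$. Then
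\[
\EE[f(U_1)e^{\mathrm iyU_1}]=-\mathrm i\{\chi'(y)+\sigma^2y\chi(y)\}\,e^{-\gamma^2\sigma^2y^2/2}.
\]
If $f(U_1)$ vanished almost surely, then $\chi(y)=e^{-\sigma^2y^2/2}$, which is excluded. So $\mathrm{Cov}(V_1,f(U_1))=\EE f(U_1)^2>0$.

By the central limit theorem, $n^{-1/2}\sum_i(V_i,f(U_i))$ converges to a centered normal pair $(Z_1,Z_2)$ with positive covariance. For each fixed $z$, $\Pr(|Z_1|\le z\mid Z_2>x)\to0$ as $x\to\infty$. Take $A_n=\{n^{-1/2}\sum_if(U_i)>x\}$ with $x$ large. \qed

\subsection{Proofs of Lemmas~\ref{lem:weight} and \ref{lem:copy}}

Let $P$ be the law of $Y$. Given $U=u$, the law of $Y$ is $K(u\mid y)P(dy)/q(u)$. The factor $K$ cancels, so
\[
\EE[V-\hat\mu\mid U=u]=\frac{\hat q(u)}{q(u)}\int(y-\hat\mu)\,P(dy)=(\mu-\hat\mu)\frac{\hat q(u)}{q(u)} .
\]
This is \eqref{eq:dr}. Since $q>0$, we have $\EE[\hat q(U)/q(U)]=\int\hat q=1$.

For Lemma~\ref{lem:copy}, exchanging $\varepsilon$ and $\varepsilon'$ preserves the joint law, fixes $U$, and changes the sign of $V-\mu$. \qed

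\subsection{Proof of Theorem~\ref{thm:weighted}}

The pairs $(Y_i,U_i)$ are independent. Given $U$, the $Y_i$ are therefore independent, and each has its conditional law given $U_i$. The pilots are functions of $U$, so the $V_i$ are conditionally independent.

Put $Z=\nu-\mu$. For $i\in I_0$ we have $Z_i=\hat\mu_i^{(1)}-\mu_i$. On $\mathcal A$, these coordinates contribute at most $a\sqrt m$ to $\|Z\|_T$. For $i\notin I_0$, Lemma~\ref{lem:weight} gives
\[
Z_i=(\mu_i-\hat\mu_i)\{\hat q_i(U_i)/q_i(U_i)-1\}.
\]
The bound on $\|Z\|_\infty$ follows.

Fix $j\in\{1,2\}$ and condition on $(U_l)_{l\notin I_j}$. This fixes the pilots for $I_j$ and does not alter the law of $(U_i)_{i\in I_j}$. The $Z_i$ with $i\in I_j$ are then independent and centered. Let $\mathcal A_j\supseteq\mathcal A$ be the event that these pilots have errors at most $a$ and $\rho$. It is determined by the conditioning, and on it $|Z_i|\le a\rho$. By Lemma~\ref{lem:width}, the probability that $\mathcal A_j$ holds and these coordinates contribute more than $a\rho(R+\sqrt{8x})$ is at most $e^{-x}$. Add the three contributions. \qed

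\subsection{Proof of Corollary~\ref{cor:weighted}}

Since $R\ge3^{-1/2}$, we have $a\to0$ in every case.

(a) Multiply $a$, $\delta$ and $M$ by a large constant. It then suffices to work on the event that $A\le a\le1$, $d(F_i,G_i)\le\delta$ and $\int\Psi\,dG_i\le M$ for all $i\notin I_0$, because its probability can be made arbitrarily close to one.

Fix $i\notin I_0$, and put $\Delta=\hat\mu_i-\mu_i$ and $v=u-\mu_i$. Then $q_i(u)=(k*F_i)(v)$ and $\hat q_i(u)=(k*G_i)(v-\Delta)$. By \eqref{eq:ratio} and \eqref{eq:conv}, both lie between $ck(v)$ and $Ck(v)$. The function $\log(k*F_i)$ is $L$-Lipschitz, so
\begin{equation}\label{eq:rho}
|\hat q_i(u)-q_i(u)|\le\delta\,k(v-\Delta)+(e^{La}-1)\,q_i(u)\le C(a+\delta)\,q_i(u).
\end{equation}
Theorem~\ref{thm:weighted} now gives parts (i) and (iii) of Definition~\ref{def:thin}.

For part (ii), evaluate at $u=U_i$:
\begin{equation}\label{eq:mom}
\EE[|V_i-\hat\mu_i|^r\mid U]=\frac{\hat q_i(u)^r}{q_i(u)}\int\frac{|x-\Delta|^r}{k(v-x)^{r-1}}\,dF_i(x).
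\end{equation}
For $r=4$ this is at most $C\int\Psi\,dF_i\le C$. For $r=2$ it is at least $c\int(x-\Delta)^2\Lambda(x)^{-1}dF_i(x)$, which is at least $c$ by \eqref{eq:cs}. Also $|\nu_i-\hat\mu_i|=|\Delta|\,\hat q_i(u)/q_i(u)\le Ca\to0$. So the conditional variances are bounded below for large $n$. For $i\in I_0$, part (ii) is immediate.

If $G_i$ is a point mass at zero, then $d(F_i,G_i)\le M+1$, and we may take $\delta=1$.

(b) Lemma~\ref{lem:resid} verifies the assumptions on $G_i$ in (a), with $\delta=m^{-1/2}+a$. Moreover $a\sqrt m+Ra(a+\delta)\le C(a\bar R^{1/2}+\bar Ra^2)\to0$.

(c) Here $q_i,\hat q_i\ge\omega$ and $|\hat q_i-q_i|\le A$. On $\{A\le a\}$, Theorem~\ref{thm:weighted} therefore applies with $\rho=a/\omega$. Also $|V_i|\le1+1/\omega$. Given $U$, the variable $V_i$ takes two values, which differ by at least $\hat q_i(U_i)\ge\omega$. Each has conditional probability at least $\omega\min(\mu_i,1-\mu_i)\ge\omega/M$. \qed

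\subsection{Proofs of Theorem~\ref{thm:copy} and Corollary~\ref{cor:copy}}

The pairs $(U_i,V_i)$ are independent, which gives conditional independence. Fix $i$, drop it from the notation, and put $v=U-\mu$. Given $U$, the pair $(\varepsilon,\varepsilon')$ has density
\[
w(e,x)=\frac{k(v-e-x)}{(k*F*G)(v)}
\]
with respect to $F\otimes G$. By \eqref{eq:conv}, the denominator lies between $k(v)/M^2$ and $M^2k(v)$. Hence
\[
\{M^2\Lambda(e)\Lambda(x)\}^{-1}\le w(e,x)\le M^2\Lambda(e)\Lambda(x).
\]
The upper bound gives $\EE[(V-\mu)^4\mid U]\le M^4$, and so $|\nu-\mu|\le M$. The lower bound and \eqref{eq:cs}, with $Z=\varepsilon-\varepsilon'$ and $z=\nu-\mu$, give $\Var(V\mid U)\ge c$.

By antisymmetry, $\iint(e-x)k(v-e-x)\,dF(x)\,dF(e)=0$. Therefore
\[
(\nu-\mu)\,(k*F*G)(v)=\iint(e-x)\,k(v-e-x)\,d(G-F)(x)\,dF(e).
\]
By the definition of $d$, the inner integral is at most $\delta(1+|e|)k(v-e)\le\delta H(e)k(v)$ in absolute value. Thus $|\nu-\mu|\le M^3\delta$.

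The variables $\nu_i-\mu_i$ are independent, and they are centered because each $G_i$ is centered. Lemma~\ref{lem:width} completes the proof of the theorem.

For the corollary, Lemma~\ref{lem:resid} gives $\int\Psi\,dG=O_p(1)$ and $d(F,G)=O_p(m^{-1/2}+a^2)$. Apply the theorem conditionally on the calibration data. \qed

\subsection{Proof of Theorem~\ref{thm:glm}}

\paragraph{Reduction to a fixed model.}
Suppose that a conclusion fails. Along a subsequence, we can then choose values of $U$ at which it fails conditionally, while the $O_p(1)$ quantities in Definition~\ref{def:thin} and Condition~\ref{cond:glm} stay bounded and the $o_p(1)$ quantities tend to zero. So it suffices to treat such a deterministic sequence. From now on, probabilities are conditional on these values.

Rescale $\xi$ so that $\|g\|_2=1$. Let $P$ be the projection onto $\col(X_E)$, and put
\[
\eta=X_E\theta^E,\qquad e=V-\nu,\qquad r=\nu-\dot b(\eta),\qquad\sigma^2=\sum_ig_i^2\Var(e_i)\in[c,C].
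\]
We have $\|P(\nu-\mu)\|_2\le\|\nu-\mu\|_T\to0$. Every $x\in\col(X_E)$ satisfies $\|x\|_\infty\le h_E^{1/2}\|x\|_2$. In particular $\|g\|_\infty\to0$, so $g^\top e/\sigma\to N(0,1)$ by Lyapunov's theorem. We claim that
\begin{equation}\label{eq:lin}
\xi^\top(\hat\theta^E-\theta^E)=g^\top e+o_p(1),\qquad\hat\sigma=\|g\circ(r+e)\|_2+o_p(1).
\end{equation}

\paragraph{Least squares.}
Here $\hat g=g$ and $\xi^\top(\hat\theta^E-\theta^E)=g^\top e+g^\top P(\nu-\mu)$. The residual vector is $r+e-P(\nu-\mu)-Pe$, and $\EE\|g\circ Pe\|_2^2\le Ch_E\to0$. This proves \eqref{eq:lin}.

\paragraph{General $b$.}
Put $z=P(V-\mu)$, so that $\|z\|_2=O_p(|E|^{1/2})$. The target satisfies $P\{\mu-\dot b(\eta)\}=0$. Moving the linear predictor from $\eta$ to $\eta+\Delta$, with $\Delta\in\col(X_E)$, therefore changes the empirical loss by
\[
\sum_i\{b(\eta_i+\Delta_i)-b(\eta_i)-\dot b(\eta_i)\Delta_i\}-z^\top\Delta .
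\]
If $\|\Delta\|_2\le h_E^{-1/2}$, then $\|\Delta\|_\infty\le1$, and the change is at least $c\|\Delta\|_2^2-\|z\|_2\|\Delta\|_2$. The loss is convex and $|E|h_E\to0$. So with probability tending to one the minimizer exists, and $\Delta=X_E(\hat\theta^E-\theta^E)$ satisfies $\|\Delta\|_2\le C\|z\|_2$. In particular $\|\Delta\|_\infty=o_p(1)$.

The two score equations give
\[
g^\top(V-\mu)=g^\top\{\dot b(\eta+\Delta)-\dot b(\eta)\}=g^\top D\Delta+O_p(\|g\|_\infty|E|).
\]
Since $X_E^\top Dg=\xi$, we have $g^\top D\Delta=\xi^\top(\hat\theta^E-\theta^E)$. This proves the first part of \eqref{eq:lin}.

Put $x=\hat g-g\in\col(X_E)$. From $X_E^\top\hat D\hat g=X_E^\top Dg$ we get $x^\top\hat Dx=x^\top(D-\hat D)g$. Hence $\|x\|_2\le C\|\Delta\|_\infty=o_p(1)$. By the triangle inequality,
\[
\big|\hat\sigma-\|g\circ(r+e)\|_2\big|\le C\|\hat g\|_2\|\Delta\|_\infty+\|x\|_2\|r\|_\infty+\|x\|_2\,\|P\diag(e_i^2)P\|_{\rm op}^{1/2}.
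\]
Here $\|r\|_\infty\le C$. The operator norm is $O_p(1)$, because the $\EE e_i^2$ are bounded and
\[
\EE\|P\diag(e_i^2-\EE e_i^2)P\|_F^2\le C\sum_iP_{ii}^2\le C|E|h_E .
\]
This proves the second part of \eqref{eq:lin}.

\paragraph{The sandwich variance.}
Put $B=\|g\circ r\|_2$ and $Z=B^{-1}\sum_ig_i^2r_ie_i$, with $Z=0$ if $B=0$. Both $\EE Z^2$ and $\Var(\sum_ig_i^2e_i^2)$ are at most $C\|g\|_\infty^2\to0$. Thus
\[
\|g\circ(r+e)\|_2^2=\sum_ig_i^2e_i^2+(B+Z)^2-Z^2=\sigma^2+(B+Z)^2+o_p(1).
\]
It follows that $\hat\sigma\ge\sigma-o_p(1)$, which gives coverage. It also follows that $\hat\sigma=O_p(1+\|r\|_\infty)$, which gives the length. If $\mu=\dot b(\eta)$, then $B\le\|\nu-\mu\|_\infty\to0$, so $\hat\sigma=\sigma+o_p(1)$ and the coverage tends to $1-\alpha$. \qed

\subsection{Proof of Corollary~\ref{cor:sparse}}

Consider a lasso fitted to $n'$ rows $X'$, with noise vector $w$ equal to the errors plus any added noise. Here $n'\asymp n$ or $n'=m$, so $s\log p=o(n')$. We use two standard facts \citep[Theorems 7.16 and 7.13]{wain}. First, with probability tending to one,
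\[
\|X'v\|_2^2/n'\ge c\|v\|_2^2-C(\log p/n')\|v\|_1^2\qquad\text{for all }v\in\RR^p .
\]
This implies the restricted eigenvalue condition of order $s$. Second, under that condition, a lasso with penalty $\lambda\ge2\|X'^\top w\|_\infty/n'$ satisfies $\|\hat\beta-\beta\|_2\le C\lambda\sqrt s$.

By the law of large numbers, $\|w\|_2^2\le Cn'$ with probability tending to one. Given $w$, each entry of $X'^\top w$ is centered normal with variance at most $M\|w\|_2^2$. So for large $C_0$ the requirement on $\lambda$ holds with probability tending to one.

The rows not used in the fit are independent of $\hat\beta$. Given $\hat\beta$, their prediction errors are normal with variance at most $M\|\hat\beta-\beta\|_2^2$. The maximal error is therefore $O_p(a)$, with
\[
a^2=s\log p\,\log n/n' .
\]
By \eqref{eq:Ts}, the assumed rates give the hypotheses of Corollaries~\ref{cor:weighted}(b) and \ref{cor:copy} for $T=T_s$.

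Finally, apply the first fact to the rows used for inference. It gives $\lambda_{\min}(X_E^\top X_E)\ge cn$ for all $|E|\le s$. Hence $\max_{|E|\le s}h_E\le Cs\max_{ij}X_{ij}^2/n=O_p(s\log p/n)$, and Theorem~\ref{thm:glm} applies. \qed

\subsection{Proof of Theorem~\ref{thm:minimax}}

Let $\phi$ be the standard normal density, and take $M_0=2\sup_{|y|\le1}\int\Psi(x)\phi(x-y)\,dx$.

\paragraph{Upper bound.}
Take $G_i=N(0,1)$. Use either copy thinning, or weighted thinning with $m=0$, $\hat\mu=0$ and $\hat q_i=k*\phi$. Both satisfy the constraints on $U$. In both, the conditional variances are at most $C$, and the biases $\nu_i-\mu_i$ are independent and centered. The biases are bounded by $C\delta$ and $Ca(a+\delta)$ respectively. These facts follow from Theorem~\ref{thm:copy}, and from \eqref{eq:dr}, \eqref{eq:rho} and \eqref{eq:mom}.

Choose the construction with the smaller bound. By Lemma~\ref{lem:width}, every rule satisfies
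\[
\EE|\hat t^\top(V-\mu)|\le\EE|\hat t^\top(V-\nu)|+\EE\|\nu-\mu\|_T\le C+CR\min\{\delta,a(a+\delta)\}.
\]
By Markov's inequality, the interval centered at $\hat t^\top V$ with half-width $1/\alpha$ times the right side is valid.

\paragraph{The constant term.}
Fix a valid procedure with worst-case expected length $\ell$. Use the constant rule $t$, where $\|t\|_\infty\le a$, and put $\kappa=1-2\alpha$. The laws $N(0,I)$ and $N(\kappa t,I)$ belong to $\mathcal P(a,\delta)$, and their total variation distance is at most $\kappa/2$. Under the first, $\CI$ contains both $0$ and $\kappa$ with probability at least $\kappa/2$. Hence $\ell\ge\kappa^2/2$.

\paragraph{A general lower bound.}
Let $P_+$ and $P_-$ be laws with means $\pm a_0$, where $0<a_0\le a$, and put $\bar P=(P_++P_-)/2$. Suppose that all three are permitted as coordinates in $\mathcal P(a,\delta)$. Draw independent uniform signs $S_i$, and then $Y_i\sim P_{S_i}$. Put $Z_i=\EE[S_i\mid U_i]$, and suppose that $\EE|Z_i|\ge\tau$ for all $i$. We claim that
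\begin{equation}\label{eq:lower}
\ell\ge c\,a_0\tau R .
\end{equation}

The $Z_i$ are independent, centered and bounded by one. Let $S'$ be a fresh vector of uniform signs. Symmetrization, Jensen's inequality and the contraction principle \citep[Lemma 6.3 and Theorem 4.4]{lt} give
\[
2\,\EE\|Z\|_T\ge\EE\big\|(S_i'|Z_i|)_i\big\|_T\ge\EE\big\|(S_i'\,\EE|Z_i|)_i\big\|_T\ge\tau R .
\]
Let the rule $\hat t(U)$ be a measurable maximizer of $|t^\top Z|$ over $T$. Given $U$, the $S_i$ are independent with means $Z_i$, so $\EE\{\hat t^\top(S-Z)\}^2\le1$. By Lemma~\ref{lem:width}, $\Var\|Z\|_T\le4$. Thus $|\hat t^\top S|$ is within $3$ of the constant $\EE\|Z\|_T$ in $L^2$.

Marginally $Y\sim\bar P^{\otimes n}$, under which every target is zero. So $\CI$ contains $0$ with probability at least $1-\alpha$. Given $S$, the law of $Y$ belongs to $\mathcal P(a,\delta)$ and has mean $a_0S$. So $\CI$ also contains $a_0\hat t^\top S$ with probability at least $1-\alpha$. Both hold on an event $\mathcal B$ of probability at least $\kappa$, and therefore
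\[
\ell\ge a_0\,\EE\big[|\hat t^\top S|\,1_{\mathcal B}\big]\ge a_0\kappa\tau R/2-3 .
\]
Together with $\ell\ge\kappa^2/2$, this proves \eqref{eq:lower}.

Assume from now on that $\delta>0$. To find $\tau$, we use the inequality $\EE|Z_i|\ge\EE[S_if(U_i)]/\|f\|_\infty$ for bounded $f$. To check membership in $\mathcal P(a,\delta)$, we use $d(F,G)\le\int H\,d|F-G|$.

\paragraph{First construction: shifts.}
Let $P_\pm=N(\pm a_0,1)$, with $a_0=c_1\min(a,\sqrt\delta)$. The density of $\bar P$ differs from $\phi(x)$ by at most $a_0^2\sup_{|y|\le1}|\phi''(x+y)|$. Hence $d(\bar P,N(0,1))\le Ca_0^2\le\delta$ for small $c_1$. Condition~\ref{cond:F} holds by the choice of $M_0$.

Let $f$ truncate its argument to $[-J,J]$, so that $|u-f(u)|\le u^2/J$. Since the randomization is unbiased, $\EE[S_iU_i]=a_0$. Moreover
\[
|\EE[S_i\{U_i-f(U_i)\}]|\le\frac1{2J}\int(y^2+\Gamma)\,|\phi(y-a_0)-\phi(y+a_0)|\,dy\le\frac{Ca_0}J .
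\]
Taking $J$ to be a large constant gives $\tau=ca_0$. By \eqref{eq:lower},
\begin{equation}\label{eq:low1}
\ell\ge cR\min(a^2,\delta).
\end{equation}

\paragraph{Second construction: changes of shape.}
Put $J=2\sqrt\Gamma$. For $N\sim N(0,1)$, let $p_0=\Pr(|N|\le J)$ and $p_1=\Pr(|N|\ge3J)$. Define
\[
\psi(y)=p_0\,1(|y|\ge3J)-p_1\,1(|y|\le J),\qquad w(y)=\delta_0\psi(y)+a_0\sqrt{\pi/2}\;\mathrm{sign}(y),
\]
where $\delta_0=c_2\delta$ and $a_0=\min(a,\,p_0p_1\delta_0/8)$. Let $P_\pm$ have density $(1\pm w)\phi$.

For small $c_2$ we have $|w|\le1/2$. The function $\psi$ is even and $\int\psi\phi=0$. So $P_\pm$ are probability laws with means $\pm a_0$, and $\bar P=N(0,1)$. Their densities lie between $\phi/2$ and $2\phi$, which gives Condition~\ref{cond:F}. Their centered versions are within $C(\delta_0+a_0)\le\delta$ of $N(0,1)$ in $d$, again for small $c_2$.

Take $f(u)=1(|u|>2J)$, and put $f_i(y)=\EE[f(U_i)\mid Y_i=y]$. By Chebyshev's inequality, $f_i(y)\le1/4$ for $|y|\le J$, and $f_i(y)\ge3/4$ for $|y|\ge3J$. Thus
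\[
\EE[S_if(U_i)]=\int f_i\,w\,\phi\ge\delta_0p_0p_1/2-2a_0\ge\delta_0p_0p_1/4 .
\]
We may take $\tau=c\delta$, and \eqref{eq:lower} gives
\begin{equation}\label{eq:low2}
\ell\ge cR\,\delta\min(a,\delta).
\end{equation}

\paragraph{Combining the bounds.}
If $\delta\ge a$, then \eqref{eq:low1} and \eqref{eq:low2} give $\ell\ge cR(a^2+a\delta)$. If $\delta<a$, then $\min\{\delta,a(a+\delta)\}\le2\min(a^2,\delta)$, and \eqref{eq:low1} suffices. Adding the constant term completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:sparse}}

We use the usual sparse mixture; see for example \citet{verzelen}. Let $\beta$ equal $n^{-1/2}$ on a uniformly random $s$-subset of $\{s+1,\dots,p\}$, and zero elsewhere. Let $\sigma^2=1-s/n$. Write $\Pr_1$ for the resulting law, and $\mathcal L_\beta$ for the likelihood ratio of $(X,Y)$ against $\Pr_0$ given $\beta$.

A row $(x_i,Y_i)$ is centered normal with covariance $I+B_\beta$, where $B_\beta=\left(\begin{smallmatrix}0&\beta\\ \beta^\top&0\end{smallmatrix}\right)$. Let $\beta'$ be an independent copy of $\beta$, and let $J$ be the size of the overlap of their supports. Gaussian integration gives
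\[
\EE_0[\mathcal L_\beta\mathcal L_{\beta'}]=\det(I-B_\beta B_{\beta'})^{-n/2}=(1-J/n)^{-n}\le e^{2J}.
\]
By Hoeffding's comparison of sampling without and with replacement, $\EE e^{2J}\le\{1+e^2s/(p-s)\}^s\to1$. So the laws of $(X,Y)$ under $\Pr_0$ and $\Pr_1$ have total variation distance tending to zero. The same is then true of $(X,Y,U,\CI)$.

Let $P$ be the projection onto the first $s$ columns of $X$. Take $\hat t=PU/\|PU\|_2$, with any choice in $T_s$ if $PU=0$. Under $\Pr_1$, the vector $\mu=X\beta$ is $N(0,(s/n)I)$ and is independent of $P$. Hence $\|P\mu\|_2^2=\{1+o_p(1)\}s^2/n$, which tends to infinity.

Given $(X,Y,\beta)$, the vector $U-Y$ is centered. Its covariance has operator norm $O_p(1)$ under $\Pr_1$, by the total variation bound. Therefore
\[
\mu^\top PU=\|P\mu\|_2^2+\mu^\top P\varepsilon+\mu^\top P(U-Y)=\|P\mu\|_2^2+O_p(\|P\mu\|_2),
\]
and $\|PU\|_2=O_p(\sqrt s)$. Since $s^{3/2}/n\to\infty$, it follows that $\hat t^\top\mu\to\infty$ in probability.

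Under $\Pr_1$, the interval contains $\hat t^\top\mu$ with probability at least $1-\alpha-o(1)$. By the total variation bound, it also contains $0$ with probability at least $1-\alpha-o(1)$. So its length exceeds any fixed $x$ with probability at least $1-2\alpha-o(1)$ under $\Pr_1$, and hence under $\Pr_0$. \qed

\end{document}
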